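\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\numberwithin{equation}{subsection}

\newcommand{\tg}{T_{g,n}}
\newcommand{\mg}{\mathcal M_{g,n}}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightsquigarrow}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Weil-Petersson Totally Geodesic\\ Complex Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
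\maketitle

\section{Introduction}

Let $\tg$ be the Teichm\"uller space of surfaces of genus $g$ with $n$
punctures, where $3g-3+n>0$, and let $\mg$ be the moduli space. We show
in this paper that a complex submanifold of $\tg$ which is totally
geodesic for the Weil-Petersson metric is also totally geodesic for the
Teichm\"uller metric. We deduce that these submanifolds are algebraic,
and that in moduli space they are finite in number.

The Teichm\"uller metric is complete and Finsler, while the
Weil-Petersson metric is incomplete and K\"ahler. Nevertheless Masur and
Wolf \cite{MW} proved that, a few small surfaces aside, the
Weil-Petersson isometries are the extended mapping classes, as Royden
\cite{Ro} and Earle-Kra \cite{EK} had shown for the Teichm\"uller
isometries. After the isometries one wants to know the totally geodesic
submanifolds. For the Teichm\"uller metric, a complex submanifold is
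called totally geodesic if it contains the Teichm\"uller disc through any
two of its points. Wright \cite{Wr} proved that those of dimension at
least two project to closed algebraic subvarieties of $\mg$, and that
only finitely many subvarieties arise for each $(g,n)$. Examples come
from branched covers, and there are exceptional ones of dimension two
(\cite{MMW}, \cite{EMMW}).

Less has been known for the Weil-Petersson metric, where the basic
examples are the fixed loci of finite groups of mapping classes and the
loci of unbranched covers. Serv\'an \cite{Se} proved that totally
geodesic algebraic subvarieties are locally rigid, and asked
(\cite{Se}, Question 1.5, suggested by McMullen) whether there is one
which is not a covering construction. The closest result to ours is due
to Hu and Zuo \cite{HZ}. They proved that a totally geodesic
\emph{algebraic curve} in $\mg$ is an arithmetic Teichm\"uller curve and
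that there are finitely many such curves, and they asked whether
finiteness holds for algebraic subvarieties of higher dimension. Both
papers assume algebraicity and use it in an essential way.

We make only the local assumption, and allow any dimension. We prove

\begin{thmA}
Let $N_0\subset\tg$ be a connected complex submanifold of positive
dimension, not necessarily closed, whose second fundamental form in the
Weil-Petersson metric vanishes. Then $N_0$ is an open subset of a closed
connected complex submanifold $N\subset\tg$ which contains both the
Weil-Petersson geodesic and the Teichm\"uller disc through any two of its
points.
\end{thmA}

\begin{thmB}
The image in $\mg$ of every such $N$ is a closed algebraic subvariety,
and for each $(g,n)$ only finitely many subvarieties arise in this way.
Those of dimension one are arithmetic Teichm\"uller curves.
\end{thmB}

Theorem B answers the question of Hu and Zuo, and shows that the
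algebraicity assumed in \cite{Se} and \cite{HZ} is automatic. In
particular, all germs of Weil-Petersson totally geodesic complex
submanifolds of positive dimension and codimension lie over a single
proper subvariety of $\mg$. The converse of Theorem A is false, since
there is a Teichm\"uller disc through every point in every direction.

A submanifold of $\tg$ is a \emph{covering construction} if it is
obtained by pulling back an entire Teichm\"uller space under a branched
cover, where the preimage of the marked points downstairs is the union of
the marked points upstairs and the ramification points. In a recent
preprint, Jia \cite{Jia} shows that every Teichm\"uller totally geodesic
complex submanifold of dimension at least three is a covering
construction. This gives the following, which is the only place where we
use \cite{Jia}.

\begin{corC}
If $N$ is as in Theorem A and $\dim_\CC N\neq2$, then $N$ is a covering
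construction.
\end{corC}

Serv\'an's question is thus reduced to finitely many algebraic surfaces in
each $\mg$. We do not decide it for these, and we do not treat
submanifolds which are not complex.

Here is the plan of the proof. Orthogonal projection onto the tangent
bundle of $N$ is parallel, so its transpose $\pi$ is a holomorphic
projection of the bundle of quadratic differentials over $N$. We want to
show that $\pi$ has norm one not only in $L^2$, but also in $L^1$. This
we do by a maximum principle. Suppose first that the ratio of the $L^1$
norms of $q=\pi\vp$ and $\vp$ attains its supremum over $N$. The first
variation shows that the Teichm\"uller disc of $\vp$ is tangent to $N$.
The second variation in that direction shows that $q/\vp$ has constant
argument, and so the supremum is one.

In general the supremum need not be attained, and it is not even clear
that it is finite. A maximizing sequence may go to the frontier, where
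the surface breaks into pieces, and there the second variation gives a
possibly different constant on each piece. Here we use the curvature of
the Weil-Petersson metric. The tangent spaces of $N$ are invariant under
the curvature tensor, and because the bisectional curvature of each piece
is strictly negative, their limits are sums of diagonals. This bounds
$\pi$ and makes the constants agree. Once the norm of $\pi$ is one, every
differential in its image is a maximum point, and the second variation
says that the Teichm\"uller flow is tangent to the image. Theorem A
follows. Theorem B then follows from Wright's theorem, except in
dimension one, where we show that the flat surface is tiled by a bounded
number of squares.

The principle that a holomorphic splitting of the tangent sequence can
force a submanifold to be totally geodesic goes back to Van de Ven
\cite{VdV} and Mok \cite{Mok}. For algebraic curves it was established by
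Hodge theory, by M\"oller-Viehweg \cite{MV} in the moduli space of
abelian varieties and by Hu-Zuo \cite{HZ} in $\mg$. In the other
direction, Benirschke and Serv\'an \cite{BS} showed that a Teichm\"uller
totally geodesic submanifold carries a holomorphic projection of norm
one. Our second variation is in the spirit of Royden's curvature
computation \cite{Ro}, the maximum principle is of Omori-Yau type, and
the product picture near the frontier is that of Masur \cite{Ma76} and
Minsky \cite{Min}. The equality of cylinder heights in Section 3, and its
use for arithmeticity and finiteness, were found for algebraic curves in
\cite{HZ}.

\subsection{Teichm\"uller space and its two metrics}

General references are \cite{Nag} and \cite{Wol10}. Let $X\in\tg$ have
hyperbolic metric $\rho|dz|^2$ and area element $dA$. The cotangent space
at $X$ is the space $Q(X)$ of holomorphic quadratic differentials with
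$\|q\|=\int_X|q|<\infty$. For Beltrami differentials we write
$\|\cdot\|_p$ for the $L^p$ norm with respect to $dA$, and
$\la\sigma,\tau\ra=\int_X\sigma\ov\tau\,dA$. Put
\[
\nu_q=\ov q/\rho,\qquad \sigma_q=\ov q/|q|\quad(q\ne0).
\]
Then $\int_X\sigma q=\la\sigma,\nu_q\ra$, $\|\nu_q\|_1=\|q\|$ and
$\sigma_q=\nu_q/|\nu_q|$. The $\nu_q$ form the space $B(X)$ of harmonic
Beltrami differentials. We identify $B(X)$ with the tangent space at $X$,
and $\la\cdot,\cdot\ra$ is then the Weil-Petersson metric. It is real
analytic and K\"ahler \cite{Ahl}.

We use two operators on $L^\infty(\HH)$, where $\HH$ is the upper half
plane. The first is the projection onto harmonic Beltrami differentials,
\[
P\sigma(z)=\frac{12(\im z)^2}{\pi}\int_\HH
\frac{\sigma(u+iv)}{(u+iv-\ov z)^4}\,du\,dv .
\]
It satisfies $\|P\sigma\|_\infty\le3\|\sigma\|_\infty$. The second is
$D=2(\Delta+2)^{-1}$, acting on functions, where $\Delta\ge0$ is the
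hyperbolic Laplacian; it has a positive kernel of total mass one. Both
commute with $PSL_2(\RR)$ and are symmetric on every quotient surface,
and $D$ is nonnegative on $L^2$. As their kernels are integrable, both
take weak-$*$ convergent sequences to bounded, pointwise convergent
sequences. For harmonic Beltrami differentials set
\[
\{\alpha,\beta,\gamma\}
=P\big(D(\alpha\ov\beta)\,\gamma+D(\gamma\ov\beta)\,\alpha\big).
\]
The formula of Tromba and Wolpert (\cite{Tro86}, \cite{Wol86},
\cite{Wol10}) says that the Weil-Petersson curvature
$R(\alpha,\ov\beta)\gamma$ is a fixed nonzero multiple of this triple
product. The sectional curvature is negative, and by Wolpert
(\cite{Wol87}, Corollary 5.4) the exponential map at any point is a
homeomorphism, hence a diffeomorphism, of its domain onto $\tg$.

Let $\Phi$ be the holomorphic map from the open unit ball of bounded
Beltrami differentials on $X$ onto $\tg$. Its derivative at $0$ is $P$.
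Suppose $\sigma_t$ depends holomorphically on a parameter $t$, with
$\sigma_0=0$. Let $w_t$ be the normalized quasiconformal map with
dilatation $\sigma_t$ on $\HH$ and $0$ on the lower half plane. A
holomorphic section $q_t$ of the cotangent bundle along $\Phi(\sigma_t)$
is represented by a function $q_t(w)$, $w\in w_t(\HH)$, which is
holomorphic in $(t,w)$ \cite{Be}. We call
\[
a_t=(q_t\circ w_t)(\partial w_t)^2
\]
the \emph{coefficient} of the section. It is a measurable quadratic
differential on $X$, and $q_t$ pulls back to $a_t(dz+\sigma_td\ov z)^2$.
Thus
\begin{equation}\label{eq:norm}
\|q_t\|=\int_X|a_t|\,(1-|\sigma_t|^2).
\end{equation}
The map $t\mapsto a_t$ is holomorphic into $L^1_{loc}$ by \cite{AB}, and
locally bounded in $L^1(X)$ by \eqref{eq:norm}. So it is holomorphic into
$L^1(X)$.

The \emph{Teichm\"uller disc} of $q\neq0$ is $t\mapsto\Phi(t\sigma_q)$,
$|t|<1$. Replacing the flat coordinate $\zeta$ of $q$ by
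$\zeta+t\ov\zeta$ gives a holomorphic section along the disc, with
coefficient $a_t\equiv q$. We call it the \emph{Teichm\"uller section} of
$q$. For real $t$ it is the image of $q$ under the matrix
$\operatorname{diag}(1+t,1-t)$, so its velocity at $t=0$ is that of the
Teichm\"uller flow.

\begin{lem}\label{lem:closed}
Let $t\in\CC$, and let $\sigma$ and $\dot a$ be the derivatives of
$\sigma_t$ and $a_t$ at $t=0$. On a disc in $\HH$ where $q_0=\omega^2$
with $\omega$ holomorphic and nowhere zero, we have, as distributions,
\[
\ov\partial\Big(\frac{\dot a}{2\omega}\Big)=\partial(\sigma\omega).
\]
\end{lem}
\begin{proof}
Let $v$ and $\dot q$ be the derivatives of $w_t$ and $q_t$ at $t=0$. Then
$\ov\partial v=\sigma$, the function $\dot q$ is holomorphic, and
$\dot a=\dot q+v\,\partial q_0+2q_0\,\partial v$. Hence
$\dot a/2\omega=\dot q/2\omega+\partial(\omega v)$, while
$\sigma\omega=\ov\partial(\omega v)$.
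\end{proof}

\begin{lem}\label{lem:psi}
There is a smooth proper function $\psi:\tg\to[0,\infty)$ whose Levi form
is at most $1$ on every tangent vector $P\sigma$ with
$\|\sigma\|_\infty\le1$.
\end{lem}
\begin{proof}
Let $L$ be the sum of the hyperbolic lengths of a finite filling
collection of closed geodesics. It is proper and has a positive minimum
\cite{Wol87}. The complex lengths in quasi-Fuchsian groups extend $L$ to
a holomorphic function with positive real part on $\tg\times\ov{\tg}$,
where the bar denotes the conjugate complex structure. Thus
$\log L(\Phi(t\sigma))=F(t,\ov t)$, with $F$ holomorphic on the unit
bidisc and $|\im F|<\pi/2$. The nonconstant Taylor coefficients of such
an $F$ have modulus at most $\pi$. Take $\psi=\frac1\pi\log(L/\min L)$.
\end{proof}

\subsection{Extension of the submanifold and the holomorphic projection}

\begin{lem}\label{lem:extend}
Let $N_0$ be as in Theorem A. Then $N_0$ is open in a closed connected
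complex submanifold $N$ which contains the Weil-Petersson geodesic
through any two of its points.
\end{lem}
\begin{proof}
Fix $X\in N_0$, let $U$ be the domain of $\exp_X$, and put
$N=\exp_X(U\cap T_XN_0)$. This is a closed connected real analytic
submanifold which agrees with $N_0$ near $X$. By analytic continuation it
is complex and its second fundamental form vanishes. The set of
$Y\in N_0\cap N$ with $T_YN_0=T_YN$ is closed in $N_0$. It is also open,
because a totally geodesic submanifold is locally determined by one
tangent space. So $N_0$ is an open subset of $N$. The same argument,
applied to $N$ and any $Y\in N$, shows that $N$ is open and closed in the
exponential image of $T_YN$, and so equals it.
\end{proof}

Let $N$ be as in the lemma. For $X\in N$ let $\Pi_X$ be the orthogonal
projection of $B(X)$ onto $T_XN$, and let $\pi=\pi_X$ be its transpose,
acting on $Q(X)$. Then
\[
\nu_{\pi q}=\Pi_X\nu_q ,
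\]
and the kernel of $\pi_X$ is the annihilator of $T_XN$. Denote the image
of $\pi_X$ by $V_X$.

The subbundle $TN$ is parallel along $N$ for the Levi-Civita connection,
which is also the Chern connection. We will use two consequences. First,
$\pi$ is parallel and hence \emph{holomorphic}, so that the $V_X$ form a
holomorphic subbundle $V$ of rank $\dim N$. Second, each $T_XN$ is
\emph{curvature invariant}, by which we mean that it is a complex
subspace closed under the triple product.

\subsection{Curvature invariant subspaces near the frontier}

Let $X_k$ be any sequence in $\tg$. After passing to a subsequence, its
image in the Deligne-Mumford compactification converges to a surface with
nodes, possibly none. By a \emph{piece} we mean either a node or a
component of the complement of the nodes. To each piece $i$ we attach
universal coverings $\HH\to X_k$, weights $m_k^i$, a group $G^i$ and a
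surface $S^i$.

If $i$ is a component, let $S^i=\HH/G^i$ be that component with its
complete hyperbolic metric, and let $m_k^i=1$. Choose base points on
$S^i$ and on $X_k$, and coverings, so that the pointed surfaces converge
geometrically to $S^i$ and the deck groups to $G^i$. Let $U_k^i(R)$ and
$U^i(R)$ be the balls of radius $R$ about the base points.

If $i$ is a node, let $m_k^i\to0$ be the length of the corresponding
geodesic on $X_k$, and choose the covering to send the imaginary axis
onto this geodesic. By the collar lemma the deck groups converge
geometrically to the group $G^i$ of all dilations $z\mapsto e^sz$. Let
$S^i$ be the annulus $\HH/\la z\mapsto ez\ra$. Let $U_k^i(R)$ and
$U^i(R)$ be the $R$-neighborhoods of the geodesic and of the core of
$S^i$.

A superscript $i$ on a tensor on $X_k$ denotes its lift to $\HH$ by the
$i$th covering. For fixed $R$ and large $k$ the sets $U_k^i(R)$ are
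disjoint. A compact set $\Omega\subset\HH$ maps to $X_k$ with
multiplicity at most $C_\Omega/m_k^i$, so for functions $f\ge0$ on $X_k$,
\begin{equation}\label{eq:mult}
m_k^i\int_\Omega f^i\,dA\le C_\Omega\int_{X_k}f\,dA .
\end{equation}
If $f_k$ are continuous functions on $X_k$ and $f_k^i\to f$ locally
uniformly, then $f$ is $G^i$-invariant and
\begin{equation}\label{eq:conv}
\frac1{m_k^i}\int_{U_k^i(R)}f_k\,dA\to\int_{U^i(R)}f\,dA .
\end{equation}

Let $B^i$ be the space of $G^i$-invariant harmonic Beltrami differentials
on $\HH$ which are bounded, or equivalently integrable over $S^i$. For a
component this is $B(S^i)$, and for a node it is the line spanned by
$(\im z)^2/\ov z^2$. Hence
\[
B=\bigoplus_iB^i
\]
has dimension $3g-3+n$. Norms and inner products of $G^i$-invariant
tensors are taken over $S^i$. On $B$ we use the inner product
$\la\mu,\nu\ra=\sum_i\la\mu^i,\nu^i\ra$ and the componentwise triple
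product.

We first check that nothing is lost between the pieces.

\begin{lem}\label{lem:tail}
Let $p=1$ or $\infty$ and let $\epsilon>0$. For all large $R$, and then
all large $k$, every $\nu\in B(X_k)$ has $L^p$ norm at most
$\epsilon\|\nu\|_p$ on $X_k\setminus\bigcup_iU_k^i(R)$.
\end{lem}
\begin{proof}
The set in question lies in the standard neighborhoods of the cusps and
the standard collars of the pinching geodesics, at distance at least
$R-O(1)$ from their boundaries. Write such a collar as
$\{x+is: x\in\RR/2\pi\ZZ,\ 0<s<L\}$. In this coordinate
\[
c\,(1+\min(s,L-s))^{-2}\le\rho\le C
\]
with absolute constants. So $s$ and $L-s$ are both large on our set.

Normalize $\|\nu\|_p=1$ and write $\nu=\ov u/\rho$ with $u$ holomorphic.
The mean value inequality bounds $u$ on the circles $s=1$ and $s=L-1$.
Split the Fourier series of $u$ as $u_++u_0+u_-$ according to the sign of
the frequency. Then $|u_+|\le Ce^{-s}$ and
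$|u_+|/\rho\le C(1+s)^2e^{-s}$ for $s\ge2$, and likewise for $u_-$ with
$L-s$ in place of $s$. These terms therefore contribute little to either
norm. The constant $u_0$ is the average of $u$ under rotations, so
$\ov u_0/\rho$ has $L^p$ norm at most one on the collar. If $d$ is the
distance to the core, its modulus is proportional to $\cosh^{-2}d$, while
the area element is proportional to $\cosh d$. So its norm on
$\{d\ge R\}$ is $O(e^{-R})$. A cusp is treated in the same way, with
$L=\infty$ and $u=u_+$.
\end{proof}

There are two dual notions of convergence for sequences in $B(X_k)$. We
write $\mu_k\to\mu\in B$ if $\|\mu_k\|_\infty$ is bounded and
$\mu_k^i\to\mu^i$ locally uniformly for each $i$. We write
$\nu_k\wto\nu\in B$ if $\|\nu_k\|_1$ is bounded and
$m_k^i\nu_k^i\to\nu^i$ locally uniformly for each $i$.

\begin{lem}\label{lem:limits}
(a) If $\|\mu_k\|_\infty$ is bounded, then $\mu_k\to\mu$ along a
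subsequence, and in that case
$\|\mu_k\|_\infty\to\max_i\|\mu^i\|_\infty$.

(b) If $\|\nu_k\|_1$ is bounded, then $\nu_k\wto\nu$ along a subsequence,
and in that case $\|\nu_k\|_1\to\sum_i\|\nu^i\|_1$.

(c) If $\mu_k\to\mu$ and $\nu_k\wto\nu$, then
$\la\mu_k,\nu_k\ra\to\la\mu,\nu\ra$.

(d) If $\alpha_k\to\alpha$, $\beta_k\to\beta$ and $\gamma_k\to\gamma$,
then $\{\alpha_k,\beta_k,\gamma_k\}\to\{\alpha,\beta,\gamma\}$.

(e) Along a subsequence there are linear isomorphisms $J_k:B\to B(X_k)$
such that $\mu_k\to\mu$ if and only if $J_k^{-1}\mu_k$ converges to $\mu$
in $B$.
\end{lem}
\begin{proof}
The subsequences in (a) and (b) exist by normal families, using
\eqref{eq:mult} for (b). The norms in (a) and (b) and the pairing in (c)
converge by \eqref{eq:conv} and Lemma~\ref{lem:tail}. Part (d) follows
from the continuity properties of $P$ and $D$ on $\HH$.

For (e), take an Auerbach basis $\{e_{k,j}\}$ of $B(X_k)$, so that
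$\|e_{k,j}\|_\infty=1$ and
$\|\sum_jc_je_{k,j}\|_\infty\ge\max_j|c_j|$. Pass to a subsequence with
$e_{k,j}\to e_j$. By (a) the $e_j$ are independent, so by dimension they
are a basis of $B$. Put $J_ke_j=e_{k,j}$.
\end{proof}

The next lemma says that a curvature invariant subspace of $B$ is a sum
of diagonals.

\begin{lem}\label{lem:blocks}
Let $E\subset B$ be curvature invariant. Then $E=\bigoplus_jA_j$, where
$A_j\subset\bigoplus_{i\in I_j}B^i$ for pairwise disjoint sets $I_j$ of
pieces, and for each $i\in I_j$ there is $c_i>0$ with
\[
\la\alpha^i,\beta^i\ra=c_i\la\alpha,\beta\ra
\qquad\text{for all }\alpha,\beta\in A_j .
\]
\end{lem}
\begin{proof}
On each $B^i$ the symmetry of $P$ and $D$ gives
\begin{equation}\label{eq:adj}
\la\{\alpha,\beta,\gamma\},\delta\ra
=\la\gamma,\{\beta,\alpha,\delta\}\ra ,
\end{equation}
and for nonzero $\alpha,\gamma\in B^i$ we have
\begin{equation}\label{eq:pos}
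\la\{\alpha,\alpha,\gamma\},\gamma\ra
=\int_{S^i}D(|\alpha|^2)|\gamma|^2\,dA
+\int_{S^i}D(\gamma\ov\alpha)\,\ov\gamma\alpha\,dA>0 .
\end{equation}
By \eqref{eq:adj} the family of operators $\{\alpha,\beta,\cdot\}$ on
$E$, with $\alpha,\beta\in E$, is closed under adjoints. So $E$ is an
orthogonal sum of irreducible invariant subspaces $A_j$. Let $I_j$ be the
set of pieces on which $A_j$ has a nonzero component. If $\alpha\in A_j$
and $\gamma\in A_l$ with $j\ne l$, then
$\{\alpha,\alpha,\gamma\}=\{\gamma,\alpha,\alpha\}$ lies in
$A_l\cap A_j=0$. By \eqref{eq:pos} the sets $I_j$ and $I_l$ are disjoint.
Finally, by \eqref{eq:adj} the nonnegative operator on $A_j$ which
represents the form $\la\alpha^i,\beta^i\ra$ commutes with the family. By
Schur's lemma it is a scalar $c_i$, and $c_i>0$ for $i\in I_j$.
\end{proof}

Now suppose that $E_k\subset B(X_k)$ are curvature invariant subspaces,
with orthogonal projections $\Pi_k$. Pass to a subsequence so that
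$J_k^{-1}E_k$ converges to a subspace $E\subset B$. It consists of the
limits of sequences $\mu_k\in E_k$ in the sense $\mu_k\to\mu$, and it is
curvature invariant by Lemma~\ref{lem:limits}(d). Let $A_j$, $I_j$ and
$c_i$ be as in Lemma~\ref{lem:blocks}. The weights may tend to zero at
unrelated rates, so limits in the other sense need a separate argument.

\begin{lem}\label{lem:dual}
If $\nu_k\in E_k$ and $\nu_k\wto\nu$, then $\nu^i=0$ for
$i\notin\bigcup_jI_j$, and there are $\alpha_j\in A_j$ and numbers
$t_i\ge0$ such that $\nu^i=t_i\alpha_j^i$ for $i\in I_j$.
\end{lem}
\begin{proof}
Let $\beta\in E$, and let $F$ be the projection of $B$ onto the sum of
those $B^i$ with $\beta^i\neq0$. Choose $\beta_k\in E_k$ with
$\beta_k\to\beta$. The operator $L_k=\{\beta_k,\beta_k,\cdot\}$ on
$B(X_k)$ is self-adjoint and preserves $E_k$, and $J_k^{-1}L_kJ_k$
converges to $L=\{\beta,\beta,\cdot\}$. By \eqref{eq:pos}, $L$ is
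positive definite on the image of $F$, and it vanishes on the kernel of
$F$. Fix $\delta>0$ below the positive eigenvalues of $L$, and let $F_k$
be the spectral projection of $L_k$ for the eigenvalues greater than
$\delta$. Then $F_k$ is self-adjoint and preserves $E_k$, and
$J_k^{-1}F_kJ_k\to F$ by the contour integral formula for spectral
projections.

In particular the $F_k$ are uniformly bounded for $\|\cdot\|_\infty$.
Since $\la\sigma,F_k\nu_k\ra=\la F_kP\sigma,\nu_k\ra$ for every bounded
$\sigma$, the norms $\|F_k\nu_k\|_1$ are bounded. For $\mu\in B$ we have
\[
\la J_k\mu,F_k\nu_k\ra=\la F_kJ_k\mu,\nu_k\ra\to\la F\mu,\nu\ra
=\la\mu,F\nu\ra .
\]
By Lemma~\ref{lem:limits}(b) and (c), it follows that
$F_k\nu_k\wto F\nu$.

First take $\beta$ with a nonzero component in every $A_j$. Then $F$ is
the identity on $E$. So for large $k$ the projection $F_k$ is injective
on $E_k$, and hence is the identity there. Thus $\nu=F\nu$, which is the
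first assertion.

Next take $0\ne\beta\in A_j$. We may assume $F\nu\neq0$. Write
$F_k\nu_k=s_k\gamma_k$ with $s_k>0$ and $\|\gamma_k\|_\infty=1$. Along a
subsequence $\gamma_k\to\alpha_j$, where $\alpha_j$ is a nonzero element
of $E$ fixed by $F$; that is, $\alpha_j\in A_j$. For $i\in I_j$ we have
$\alpha_j^i\ne0$, because $c_i>0$. As $m_k^is_k\gamma_k^i\to\nu^i$, the
positive numbers $m_k^is_k$ converge to some $t_i\ge0$, and
$\nu^i=t_i\alpha_j^i$.
\end{proof}

\begin{cor}\label{cor:bounded}
There is $C=C(g,n)$ such that, for every $X\in\tg$, the orthogonal
projection of $B(X)$ onto any curvature invariant subspace has norm at
most $C$ with respect to $\|\cdot\|_1$.
\end{cor}
\begin{proof}
Otherwise we find $X_k$, $E_k$ as above and $\eta_k\in B(X_k)$ with
$\|\eta_k\|_1\to0$, such that $\nu_k=\Pi_k\eta_k$ has $\|\nu_k\|_1=1$. We
may assume $\nu_k\wto\nu$, and then $\nu\ne0$. For $\mu_k\in E_k$ we have
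$\la\mu_k,\nu_k\ra=\la\mu_k,\eta_k\ra$, so in the limit $\nu$ is
orthogonal to $E$. But by Lemma~\ref{lem:dual},
\[
\Big\la\sum_j\alpha_j,\nu\Big\ra
=\sum_j\sum_{i\in I_j}t_i\|\alpha_j^i\|_2^2>0 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:phase}
Let $0\neq\eta_k\in B(X_k)$ be bounded in $L^1$, and put
$\nu_k=\Pi_k\eta_k$ and $\sigma_k=\eta_k/|\eta_k|$. Suppose that
$P\sigma_k\in E_k$. Pass to a subsequence so that $\eta_k\wto\eta$,
$\nu_k\wto\nu$, and $\sigma_k^i\to\sigma^i$ weak-$*$ for each $i$. Then
each $\la\sigma^i,\nu^i\ra$ is real and nonnegative, and
\[
\sum_i\la\sigma^i,\nu^i\ra=\lim_k\|\eta_k\|_1 .
\]
\end{lem}
\begin{proof}
Each $\sigma^i$ is $G^i$-invariant, and $P\sigma_k\to\mu\in E$ with
$\mu^i=P\sigma^i$. So $\sigma^i$ and $\mu^i$ have the same pairing with
$B^i$. If $\eta^i\ne0$ then $\sigma^i=\eta^i/|\eta^i|$. Hence
$\la\mu^i,\eta^i\ra=\|\eta^i\|_1$ for every $i$. By
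Lemma~\ref{lem:limits}(c), $\eta-\nu$ is orthogonal to $E$. Thus
$\la\mu,\nu\ra=\la\mu,\eta\ra=\sum_i\|\eta^i\|_1$, which gives the
formula.

Now write $\mu=\sum_j\mu_j$ with $\mu_j\in A_j$. By
Lemmas~\ref{lem:blocks} and \ref{lem:dual},
\[
\la\sigma^i,\nu^i\ra=t_ic_i\la\mu_j,\alpha_j\ra\qquad(i\in I_j).
\]
For fixed $j$ these are nonnegative multiples of a single complex number.
Their sum is
$\la\mu_j,\nu\ra=\la\mu_j,\eta\ra=\sum_{i\in I_j}\|\eta^i\|_1\ge0$, so
each of them is nonnegative. On the remaining pieces $\nu^i=0$.
\end{proof}

\section{Proof of Theorem A}

Let $N$ be given by Lemma~\ref{lem:extend}, with its projection $\pi$ and
bundle $V$. Let $\|\pi_X\|$ be the operator norm of $\pi_X$ for the norm
$\int_X|q|$, and put
\[
\lambda=\sup_{X\in N}\|\pi_X\| .
\]
Then $\lambda\ge1$ because $\pi$ is a nonzero projection, and
$\lambda<\infty$ by Corollary~\ref{cor:bounded}. We begin with the
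computation at a maximum point. Let $\psi$ be the function of
Lemma~\ref{lem:psi}.

\begin{prop}\label{prop:max}
Let $\epsilon\ge0$, and suppose that the function
\[
(X,\vp)\mapsto e^{-\epsilon\psi(X)}\,\frac{\|\pi\vp\|}{\|\vp\|},
\qquad X\in N,\quad 0\ne\vp\in Q(X),
\]
attains its maximum at $(X,\vp)$. Put $q=\pi\vp$ and $\sigma=\sigma_\vp$.

(a) The vector $P\sigma$ is tangent to $N$.

(b) There are a holomorphic family $\sigma_t=t\sigma+O(t^2)$ with
$\Phi(\sigma_t)\in N$, and a holomorphic section $q_t$ of $V$ along it
with $q_0=q$, whose coefficient satisfies
\[
\int_X\frac{|\dot a|^2}{|q|}\le4\epsilon\|q\| .
\]

(c) If $\epsilon=0$ and $\vp=q$, the Teichm\"uller section of $q$ is
tangent at $t=0$ to the total space of $V$.
\end{prop}
\begin{proof}
Since $\vp\ne0$ almost everywhere, dominated convergence gives, for any
integrable $b$ and for $s\to0$ in $\CC$,
\begin{equation}\label{eq:deriv}
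\int_X|\vp+sb|=\|\vp\|+\re\Big(s\int_X\sigma b\Big)+o(|s|).
\end{equation}
If $b\in\ker\pi_X$, then $\|\vp+sb\|\ge\|\vp\|$ by maximality, and so
$\int_X\sigma b=0$. As $\ker\pi_X$ is the annihilator of $T_XN$, this
proves (a).

Choose a holomorphic curve $f$ in $N$ with $f(0)=X$ and $f'(0)=P\sigma$.
The derivative of $\Phi(t\sigma+h)$ with respect to $h\in B(X)$ is the
identity at the origin. By the implicit function theorem,
\[
f(t)=\Phi(\sigma_t),\qquad\sigma_t=t\sigma+h(t),
\]
where $h(t)\in B(X)$ is holomorphic and $h(t)=O(t^2)$. Since
$|\sigma|=1$, we have $|\sigma_t|^2=|t|^2+O(|t|^3)$ uniformly on $X$.

Using a local trivialization, extend the Teichm\"uller section of $\vp$,
which is defined for $h=0$, to a holomorphic section $\vp(t,h)$ along
$\Phi(t\sigma+h)$. Its coefficient is holomorphic in $(t,h)$ and equals
$\vp$ when $h=0$. Hence $\vp_t=\vp(t,h(t))$ has coefficient
$\vp+t^2b+O(t^3)$ in $L^1$, for some $b$. By \eqref{eq:norm} and
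\eqref{eq:deriv},
\[
\|\vp_t\|=\|\vp\|(1-|t|^2)+\re\Big(t^2\int_X\sigma b\Big)+o(|t|^2).
\]
In the Taylor expansion of $\psi(f(t))$ the coefficient of $|t|^2$ is at
most one. So there is a polynomial $r(t)=r_1t+r_2t^2$, with $r_1=0$ if
$\epsilon=0$, such that
\[
\log\frac{\|\vp_t\|}{\|\vp\|}+\epsilon\psi(f(t))-\epsilon\psi(X)
\le\re r(t)-(1-\epsilon)|t|^2+o(|t|^2).
\]
Put $q_t=e^{-r(t)}\pi\vp_t$. This is a holomorphic section of $V$,
because $\pi$ is holomorphic. By maximality,
\[
\|q_t\|\le\|q\|\big(1-(1-\epsilon)|t|^2+o(|t|^2)\big).
\]
In terms of the coefficient $a_t$ of $q_t$, formula \eqref{eq:norm} turns
this into
\begin{equation}\label{eq:upper}
\int_X|a_t|\le\|q\|\big(1+\epsilon|t|^2+o(|t|^2)\big).
\end{equation}

The power series of $a_t$ converges absolutely in $L^1$. Hence for almost
every $z$ the function $t\mapsto a_t(z)$ is holomorphic on a fixed disc,
with $a_0(z)=q(z)\ne0$. For such $z$ the quantity
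\[
\frac1{s^2}\Big(\frac1{2\pi}\int_0^{2\pi}|a_{se^{i\theta}}(z)|\,d\theta
-|q(z)|\Big)
\]
is nonnegative by subharmonicity, and it tends to
$|\dot a(z)|^2/(4|q(z)|)$ as $s\to0$. Fatou's lemma and \eqref{eq:upper}
now give (b).

In the situation of (c) we get $\dot a=0$. So $q_t$ and $\vp_t$ are
sections along the same curve, and both have coefficient $q+O(t^2)$. By
\eqref{eq:norm} they agree to first order. Since $h(t)=O(t^2)$, the curve
$\vp_t$ in the cotangent bundle agrees to first order with the
Teichm\"uller section $\vp(t,0)$. As $q_t$ lies in $V$, this proves (c).
\end{proof}

\begin{claim}\label{claim:one}
$\lambda=1$.
\end{claim}
\begin{proof}
The function $\|\pi_X\|$ is continuous and bounded, $N$ is closed, and
$\psi$ is proper. So for $\epsilon=1/k$ the maximum in
Proposition~\ref{prop:max} is attained, say at $(X_k,\vp_k)$. For every
$Y\in N$ we have $\|\pi_{X_k}\|\ge e^{-\psi(Y)/k}\|\pi_Y\|$, and
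therefore $\|\pi_{X_k}\|\to\lambda$. Scale $\vp_k$ so that
$q_k=\pi\vp_k$ has norm one. Then $\|\vp_k\|\to1/\lambda$.

Apply Section 1.3 with $E_k=T_{X_k}N$ and $\eta_k=\nu_{\vp_k}$, so that
$\nu_k=\nu_{q_k}$ and $\sigma_k=\sigma_{\vp_k}$. The hypothesis of
Lemma~\ref{lem:phase} holds by Proposition~\ref{prop:max}(a). Along a
subsequence we obtain limits $\nu^i$ and $\sigma^i$ with
\begin{equation}\label{eq:three}
\sum_i\|\nu^i\|_1=1,\qquad\la\sigma^i,\nu^i\ra\ge0,\qquad
\sum_i\la\sigma^i,\nu^i\ra=\frac1\lambda .
\end{equation}

Fix a piece $i$ with $\nu^i\ne0$, and write $\nu^i=\ov{q^i}/\rho$, so
that $m_k^iq_k^i\to q^i$ locally uniformly. Let $\Omega$ be a disc whose
closure lies in $\HH$ and contains no zero of $q^i$. On $\Omega$ choose
square roots $\omega_k$ of $m_k^iq_k^i$ converging uniformly to a square
root $\omega$ of $q^i$. Let $\dot a_k$ be given by
Proposition~\ref{prop:max}(b), and put
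$b_k=m_k^i\dot a_k^i/2\omega_k$ on $\Omega$ and $b_k=0$ elsewhere. By
Lemma~\ref{lem:closed},
\[
\ov\partial b_k=\partial(\sigma_k^i\omega_k)\quad\text{on }\Omega ,
\]
and by \eqref{eq:mult},
\[
\int_\Omega|b_k|^2\,dx\,dy
\le\frac{C_\Omega}4\int_{X_k}\frac{|\dot a_k|^2}{|q_k|}
\le\frac{C_\Omega}k .
\]

Let $\mathcal T$ be the inverse Beurling transform, the isometry of
$L^2(\CC)$ with $\partial\circ\mathcal T=\ov\partial$. By Weyl's lemma
the functions $\sigma_k^i\omega_k-\mathcal Tb_k$ are antiholomorphic on
$\Omega$. They converge weakly in $L^2(\Omega)$ to $\sigma^i\omega$, and
hence they converge locally uniformly. Thus $\sigma^i\omega$ is
antiholomorphic. Moreover, since $\mathcal Tb_k\to0$ in $L^2$, the
convergence $\sigma_k^i\to\sigma^i$ is strong in $L^2_{loc}(\Omega)$, and
so $|\sigma^i|=1$. It follows that $\sigma^i\omega/\ov\omega$ is
antiholomorphic of modulus one, and is therefore constant.

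The complement of the zeros of $q^i$ is connected, so
$\sigma^i=u_i\nu^i/|\nu^i|$ on $\HH$ for a constant $u_i$ of modulus one.
Then $\la\sigma^i,\nu^i\ra=u_i\|\nu^i\|_1$. The inequality in
\eqref{eq:three} forces $u_i=1$, and the two equalities give $\lambda=1$.
\end{proof}

\noindent{\bf Remark.} Holomorphicity alone would not make the constants
$u_i$ agree. Along the diagonal of the bidisc, the constant projection
$(x,y)\mapsto(x+y)(2,-1)$ of the cotangent bundle is holomorphic, its
kernel is the conormal bundle, and its $\ell^1$ norm is $3$. It is
Lemma~\ref{lem:phase} which excludes such a limit.

\begin{claim}\label{claim:flow}
The set $V^\times$ of nonzero differentials in $V$ is invariant under the
Teichm\"uller flow.
\end{claim}
\begin{proof}
By Claim~\ref{claim:one}, every $q\in V^\times$ is a maximum point in
Proposition~\ref{prop:max} with $\epsilon=0$. By part (c), the velocity of
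the flow is tangent to $V^\times$ at each of its points.

To integrate this we pass to a stratum, where the flow is smooth. The
bundle of nonzero quadratic differentials over $\tg$ is divided into
finitely many strata according to the orders of the differential at its
zeros and at the punctures. Each stratum is a complex submanifold, equal
to a difference of two analytic sets. The flow is continuous on the whole
bundle, preserves each stratum, and is linear in period coordinates on
the stratum (\cite{Ve90}, \cite{MS}). Now $V^\times$ is a closed
connected complex submanifold of the bundle, so one stratum $\mathcal S$
meets it in a dense open subset. Then $V^\times\cap\mathcal S$ is a
closed submanifold of $\mathcal S$ to which the smooth generator of the
flow is tangent, and so it is invariant. By continuity its closure
$V^\times$ is invariant.
\end{proof}

Since $V^\times$ is also invariant under multiplication by scalars, $N$
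contains the Teichm\"uller disc of every $q\in V^\times$. Fix $X\in N$.
By Teichm\"uller's theorem the map $q\mapsto\Phi(\tanh(\|q\|)\sigma_q)$,
with $0\mapsto X$, is a homeomorphism of $Q(X)$ onto $\tg$. It takes
$V_X$ to a closed subset of $N$. As $\dim V_X=\dim N$, this subset is
open in $N$ by invariance of domain, and so it is all of $N$. Hence every
point of $N$ lies on a Teichm\"uller disc through $X$ which is contained
in $N$. Together with Lemma~\ref{lem:extend}, this proves Theorem A.
\qed

\section{Proof of Theorem B}

If $\dim N\ge2$, then by Theorem A and Wright's theorem (\cite{Wr},
Theorems 1.1 and 1.2, quoted in the introduction) the image of $N$ is one
of finitely many closed algebraic subvarieties of $\mg$.

So let $\dim N=1$. By Section 2, $N$ is a Teichm\"uller disc and
$V^\times$ is the $GL_2^+(\RR)$-orbit of the differentials generating it.
For $q\in V^\times$ the vector $P\sigma_q$ lies in $T_XN=\CC\nu_q$.
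Pairing with $\nu_q$, and using the bound on $P$, we find $c=c(q)>0$ such
that
\begin{equation}\label{eq:balance}
P\sigma_q=c\,\nu_q,\qquad c\,|\nu_q|\le3,\qquad
\int_Xc\,|\nu_q|\,|q|=\int_X|q| .
\end{equation}
By a \emph{cylinder} of $q$ we mean a maximal open flat cylinder free of
zeros and punctures. Each of its two boundary components contains a zero
or a puncture, and its core is essential and nonperipheral \cite{Str}.

\begin{prop}\label{prop:heights}
If $q\in V^\times$ has a cylinder in some direction, then all cylinders
in that direction have the same height, and their closures cover the
surface.
\end{prop}
\begin{proof}
We may assume that the direction is horizontal. Let $(X_k,q_k)$ be
obtained from $(X,q)$ by stretching the vertical direction by the factor
$k$, and identify the points of $X_k$ and $X$ by the stretch map. Write
$\sigma_k$, $\nu_k$, $c_k$ for the terms of \eqref{eq:balance} at $q_k$.
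We will find the pointwise limit of $c_k|\nu_k|$.

Consider a horizontal cylinder of $q$ of height $h$ and circumference
$b$, and let $\ell_k$ be the hyperbolic length on $X_k$ of the geodesic
homotopic to its core. The annular cover has modulus $\pi/\ell_k$ and
contains the stretched cylinder, and the stretch map is
$k$-quasiconformal. So
\[
\ell_1\le k\ell_k\le\pi b/h .
\]
Pass to a subsequence with $k\ell_k/b\to\kappa>0$. Uniformize $X_k$ by
the strip $\Sigma=\{0<\im w<\pi\}$, with $\rho=\sin^{-2}(\im w)$, so that
the core acts by $w\mapsto w+\ell_k$. Write $q_k=k^2u_k(w)\,dw^2$. Since
$\|q_k\|=k\|q\|$, inequality \eqref{eq:mult} with weight $\ell_k$ shows
that the $u_k$ form a normal family. They have period $\ell_k\to0$, so
along a subsequence they converge to a constant $u$, uniformly on closed
horizontal substrips.

On the universal cover $\{0<\im z<h\}$ of the cylinder use the coordinate
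in which $q_k=k^2dz^2$. The inclusion of the cylinder lifts to a
holomorphic map $f_k$ into $\Sigma$ with
\[
f_k(z+b/k)=f_k(z)+\ell_k,\qquad(u_k\circ f_k)\,(f_k')^2=1 .
\]
After real translations, a subsequence of the $f_k$ converges. By the
first equation the limit is $z\mapsto\kappa z+iy_0$, and by the second
$u=\kappa^{-2}$. The image of the limit is all of $\Sigma$. For otherwise
one of its boundary lines lies inside $\Sigma$. Near that line $u_k$ is
uniformly close to $\kappa^{-2}$, so the flat coordinate
$f_k^{-1}=\int\sqrt{u_k}\,dw$ continues univalently across it, onto a
region containing a strip strictly wider than $\{0<\im z<h\}$. Then one
boundary component of the cylinder contains no zero or puncture, which is
impossible. Hence $\kappa=\pi/h$ and $y_0=0$. As these values do not
depend on the subsequence, we have along the whole sequence
\[
\sigma_k\to1,\qquad k^{-2}\nu_k\to(h/\pi)^2\sin^2(\im w),
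\]
locally uniformly on $\Sigma$.

In the strip, $P1$ is harmonic and invariant under real translations, so
it is a multiple of $\sin^2(\im w)$. Pairing with $\sin^2(\im w)$ over a
quotient annulus shows that the multiple is $2$. The equation
$P\sigma_k=c_k\nu_k$ therefore gives
\begin{equation}\label{eq:height}
k^2c_k\to2\pi^2/h^2 .
\end{equation}
The left side does not depend on the cylinder, so all the heights are
equal. We also see that at a point of height $y$ in a horizontal
cylinder, $c_k|\nu_k|$ tends to $2\sin^2(\pi y/h)$. This limit has
average one over the cylinder.

Now let $x$ be a regular point of $q$ in no horizontal cylinder. We claim
that $c_k|\nu_k|(x)\to0$. Suppose instead that it stays bounded away from
zero along a subsequence. Lift $c_kq_k$ to the unit disc, with $x$ at the
origin. Because $c_k|\nu_k|\le3$, the lifts form a normal family, and
their limits do not vanish at the origin. So in the flat metric of
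$c_kq_k$ the point $x$ is the center of an immersed Euclidean disc of
definite radius, free of zeros and punctures. By \eqref{eq:height}, in
the metric of $q_k$ the radius is at least $\delta k$ for some
$\delta>0$. On $(X,q)$ this gives an immersed ellipse with horizontal
semi-axis $\delta k$ and vertical semi-axis $\delta$. Letting
$k\to\infty$, we see that the horizontal leaf through $x$ stays at
distance at least $\delta$ from the zeros and punctures. But a leaf which
is not closed has a zero or a puncture in its closure \cite{Str}. So $x$
lies in a horizontal cylinder, a contradiction.

The measure $|q_k|$ is $k$ times $|q|$, so the last equation of
\eqref{eq:balance} reads $\int_Xc_k|\nu_k|\,|q|=\|q\|$. By dominated
convergence the left side tends to the total area of the horizontal
cylinders. They therefore have full area, and their closures cover the
surface.
\end{proof}

By a theorem of Masur \cite{Ma86}, every nonzero integrable quadratic
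differential has cylinders in a dense set of directions. Take
$q\in V^\times$ and two such directions. Applying an element of
$GL_2^+(\RR)$ and Proposition~\ref{prop:heights}, we may arrange that
they are horizontal and vertical, and that all cylinders in both
directions have height one. The horizontal and vertical saddle
connections then cut the surface into rectangles. Each rectangle crosses
one horizontal and one vertical cylinder, so it is a unit square. Thus
the surface is tiled by unit squares, with all zeros and punctures at
vertices. Its Veech group is then commensurable with $SL_2(\ZZ)$, and $N$
projects to a closed algebraic curve in $\mg$, an arithmetic
Teichm\"uller curve (\cite{Ve89}, \cite{GJ}).

It remains to bound the number of squares. By the nondivergence theorem
of Minsky and Weiss \cite{MiW}, there is a compact set $K$ of unit area
differentials over $\mg$ which meets every $SL_2(\RR)$-orbit of unit area
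differentials. A cylinder persists under small changes of the
differential, with nearly the same direction and at least half its
height. So by compactness there is $\delta=\delta(g,n)>0$ such that every
differential in $K$ has two nonparallel cylinders of height at least
$\delta$. Choose $q\in V^\times$ lying over $K$, and use the directions of
these two cylinders. Before normalization the tiles are parallelograms of
area at least $\delta^2$, so there are at most $\delta^{-2}$ of them.
There are only finitely many ways to glue a bounded number of squares and
to choose the punctures among the vertices, and these data determine the
image of $N$ in $\mg$. This proves Theorem B.
\qed

\medskip
\noindent{\it Proof of Corollary C.} If $\dim N\ge3$, combine Theorem A
with Jia's theorem \cite{Jia}. If $\dim N=1$, take the square-tiled
differential $q$ found above. Its flat coordinate, with the vertices at
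points of $\ZZ[i]$, is well defined up to the maps $z\mapsto\pm z+m$,
$m\in\ZZ[i]$. The quotient of $\CC$ by these maps is a sphere with four
marked points, and the flat coordinate defines a branched cover onto it
under which $dz^2$ pulls back to $q$. The preimages of the four points
are the vertices, the midpoints of the edges and the centers of the
squares. They include all the punctures and ramification points. They are
all ramified except the vertices of angle $\pi$, which are punctures.
Hence $N$ is the covering construction obtained by pulling back $T_{0,4}$.
\qed

\begin{thebibliography}{EMMW}

\bibitem{Ahl} L. Ahlfors, Some remarks on Teichm\"uller's space of
Riemann surfaces, {\em Ann. of Math.} {\bf 74} (1961) 171--191.

\bibitem{AB} L. Ahlfors, L. Bers, Riemann's mapping theorem for variable
metrics, {\em Ann. of Math.} {\bf 72} (1960) 385--404.

\bibitem{BS} F. Benirschke, C. Serv\'an, Isometric embeddings of
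Teichm\"uller spaces are covering constructions, arXiv:2305.04153.

\bibitem{Be} L. Bers, Holomorphic differentials as functions of moduli,
{\em Bull. Amer. Math. Soc.} {\bf 67} (1961) 206--210.

\bibitem{EK} C. Earle, I. Kra, On isometries between Teichm\"uller
spaces, {\em Duke Math. J.} {\bf 41} (1974) 583--591.

\bibitem{EMMW} A. Eskin, C. McMullen, R. Mukamel, A. Wright, Billiards,
quadrilaterals and moduli spaces, {\em J. Amer. Math. Soc.} {\bf 33}
(2020) 1039--1086.

\bibitem{GJ} E. Gutkin, C. Judge, Affine mappings of translation
surfaces: geometry and arithmetic, {\em Duke Math. J.} {\bf 103} (2000)
191--213.

\bibitem{HZ} T. Hu, K. Zuo, Finiteness of algebraic Weil-Petersson
totally geodesic curves in pointed moduli spaces, arXiv:2610.35086.

\bibitem{Jia} L. Jia, Totally geodesic submanifolds of Teichm\"uller
space in complex dimension at least three, arXiv:2609.15602.

\bibitem{Ma76} H. Masur, The extension of the Weil-Petersson metric to
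the boundary of Teichm\"uller space, {\em Duke Math. J.} {\bf 43} (1976)
623--635.

\bibitem{Ma86} H. Masur, Closed trajectories for quadratic differentials
with an application to billiards, {\em Duke Math. J.} {\bf 53} (1986)
307--314.

\bibitem{MS} H. Masur, J. Smillie, Hausdorff dimension of sets of
nonergodic measured foliations, {\em Ann. of Math.} {\bf 134} (1991)
455--543.

\bibitem{MW} H. Masur, M. Wolf, The Weil-Petersson isometry group,
{\em Geom. Dedicata} {\bf 93} (2002) 177--190.

\bibitem{MMW} C. McMullen, R. Mukamel, A. Wright, Cubic curves and
totally geodesic subvarieties of moduli space, {\em Ann. of Math.}
{\bf 185} (2017) 957--990.

\bibitem{Min} Y. Minsky, Extremal length estimates and product regions in
Teichm\"uller space, {\em Duke Math. J.} {\bf 83} (1996) 249--286.

\bibitem{MiW} Y. Minsky, B. Weiss, Nondivergence of horocyclic flows on
moduli space, {\em J. Reine Angew. Math.} {\bf 552} (2002) 131--177.

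\bibitem{Mok} N. Mok, On holomorphic immersions into K\"ahler manifolds
of constant holomorphic sectional curvature, {\em Sci. China Ser. A}
{\bf 48} (2005), suppl., 123--145.

\bibitem{MV} M. M\"oller, E. Viehweg, Kobayashi geodesics in
$\mathcal A_g$, {\em J. Diff. Geom.} {\bf 86} (2010) 355--379.

\bibitem{Nag} S. Nag, {\em The Complex Analytic Theory of Teichm\"uller
Spaces}, Wiley, New York (1988).

\bibitem{Ro} H. Royden, Automorphisms and isometries of Teichm\"uller
space, in {\em Advances in the Theory of Riemann Surfaces}, Ann. of Math.
Studies {\bf 66} (1971) 369--383.

\bibitem{Se} C. Serv\'an, Local rigidity of covering constructions and
Weil-Petersson subvarieties of the moduli space of curves,
arXiv:2509.25523.

\bibitem{Str} K. Strebel, {\em Quadratic Differentials}, Springer, Berlin
(1984).

\bibitem{Tro86} A. Tromba, On a natural algebraic affine connection on
the space of almost complex structures and the curvature of Teichm\"uller
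space with respect to its Weil-Petersson metric, {\em Manuscripta Math.}
{\bf 56} (1986) 475--497.

\bibitem{VdV} A. Van de Ven, A property of algebraic varieties in complex
projective spaces, in {\em Colloque de G\'eom\'etrie Diff\'erentielle
Globale (Bruxelles, 1958)}, Louvain (1959) 151--152.

\bibitem{Ve89} W. Veech, Teichm\"uller curves in moduli space, Eisenstein
series and an application to triangular billiards, {\em Invent. Math.}
{\bf 97} (1989) 553--583.

\bibitem{Ve90} W. Veech, Moduli spaces of quadratic differentials,
{\em J. Analyse Math.} {\bf 55} (1990) 117--171.

\bibitem{Wol86} S. Wolpert, Chern forms and the Riemann tensor for the
moduli space of curves, {\em Invent. Math.} {\bf 85} (1986) 119--145.

\bibitem{Wol87} S. Wolpert, Geodesic length functions and the Nielsen
problem, {\em J. Diff. Geom.} {\bf 25} (1987) 275--296.

\bibitem{Wol10} S. Wolpert, {\em Families of Riemann Surfaces and
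Weil-Petersson Geometry}, CBMS Regional Conference Series {\bf 113},
Amer. Math. Soc. (2010).

\bibitem{Wr} A. Wright, Totally geodesic submanifolds of Teichm\"uller
space, {\em J. Diff. Geom.} {\bf 115} (2020) 565--575.

\end{thebibliography}
\end{document}
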